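\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\DeclareMathOperator{\Imaginary}{Im}
\DeclareMathOperator{\Real}{Re}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\tr}{tr}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}

\begin{document}
\title[Positive CR Yamabe constants]{Positive CR Yamabe constants on the boundaries of Stein domains}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 32V05; Secondary 32Q28, 32V20, 53C21}
\keywords{CR Yamabe constant; Paneitz operator; Stein domain; surgery}

\begin{abstract}
We show that every strictly pseudoconvex domain in a Stein manifold can be shrunk, through strictly pseudoconvex domains, until the CR Yamabe constant of its boundary exceeds a positive number depending only on the dimension. Consequently, a closed contact three-manifold carries a CR structure with positive CR Yamabe constant and nonnegative Paneitz operator if and only if it is Stein fillable. The proof gives a surgery theorem for handles of every index.
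\end{abstract}

\maketitle

\section{Introduction}

Much of global analysis on CR three-manifolds rests on two hypotheses: that the CR Yamabe constant is positive and that the Paneitz operator is nonnegative. They are assumed in the embedding theorem of Chanillo--Chiu--Yang~\cite{CCY12} and in the positive mass theorem of Cheng--Malchiodi--Yang~\cite{CMY}. They are also assumed in the sharp bound $\int Q'\leq16\pi^2$ of Case--Yang~\cite{CY} and its refinement to an integral formula by Case--Cheng--Yang~\cite{CCY19}. Takeuchi~\cite{T} proved that the second hypothesis holds on every closed embeddable CR three-manifold. One would like to know which manifolds can satisfy the first as well, and which manifolds have positive CR Yamabe constant in higher dimensions; see~\cite{Ch} for a survey of the role of this condition.

We fix notation as follows. Let $(M^{2n+1},J,\theta)$ be a closed strictly pseudoconvex pseudohermitian manifold with Tanaka--Webster scalar curvature $R$, and put $N:=n+1$ and $2^*:=2N/n$. The \emph{CR Yamabe constant} is
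\[
 Y(M):=\inf_{u\neq0}\frac{\cQ(u)}{\lVert u\rVert_{2^*}^2},\qquad
 \cQ(u):=\int_M\Bigl(\frac{4N}{n}\lvert\partial_bu\rvert^2+Ru^2\Bigr)\,\theta\wedge d\theta^n ,
\]
where $u$ is real and $\lvert\partial_bu\rvert^2=u_\alpha u^\alpha$. It does not depend on $\theta$, and it is positive exactly when some contact form has $R>0$~\cite{JL}. We set $Y(\emptyset):=+\infty$. By a \emph{Stein domain} we mean a relatively compact, smoothly bounded, strictly pseudoconvex domain in a Stein manifold. A contact manifold is \emph{Stein fillable} if it is contactomorphic to the boundary of a Stein domain.

The analogy with Riemannian geometry suggests that $Y>0$ should restrict the topology severely. Our main result is that, for boundaries of Stein domains, it imposes no restriction at all:

\begin{theorem}
\label{thm:main}
For each $n\geq1$ there is a constant $\Lambda_n>0$ with the following property. Given any Stein domain $\Omega$ of complex dimension $n+1$, there is a smooth decreasing family of Stein domains $\Omega_s\subset\Omega$, $0\leq s\leq1$, such that $\Omega_0=\Omega$ and
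\[ Y(\partial\Omega_1)>\Lambda_n . \]
In particular, every Stein fillable contact manifold carries an embeddable CR structure and a contact form of positive Tanaka--Webster scalar curvature.
\end{theorem}

In dimension three this determines the contact manifolds on which the two hypotheses above can be met.

\begin{corollary}
\label{cor:three}
A closed connected contact three-manifold carries a compatible CR structure with positive CR Yamabe constant and nonnegative Paneitz operator if and only if it is Stein fillable.
\end{corollary}

The corollary applies to the link of every normal surface singularity and to every Legendrian surgery on the standard three-sphere. It therefore covers many aspherical manifolds, none of which has a Riemannian metric of positive scalar curvature. Hypersurfaces in $\mathbb{C}^2$ admit pseudo-Einstein contact forms~\cite{FH}, so we also learn that every Stein domain in $\mathbb{C}^2$ can be deformed to one whose boundary satisfies all the assumptions of~\cite[Theorem~1]{CCY19}. In higher dimensions we obtain:

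\begin{corollary}
\label{cor:groups}
If $n\geq2$, every finitely presented group is the fundamental group of a closed strictly pseudoconvex CR manifold $M^{2n+1}$ with $Y(M)>\Lambda_n$.
\end{corollary}

Theorem~\ref{thm:main} is a special case of a surgery theorem. A \emph{Stein cobordism} is a compact domain $V=\{a\leq\phi\leq b\}$ in a complex manifold, where $\phi$ is strictly plurisubharmonic near $V$ and $a<b$ are regular values. We write $\partial_+V=\{\phi=b\}$ and $\partial_-V=\{\phi=a\}$; the latter may be empty. The cobordism is \emph{trivial} if $\phi$ can be chosen without critical points.

\begin{theorem}
\label{thm:surgery}
Let $V$ be a Stein cobordism of complex dimension $n+1\geq2$, and suppose that $0<y\leq\Lambda_n$ and $Y(\partial_-V)>y$. Then there is a trivial Stein cobordism $V'\subset V$ with $\partial_+V'=\partial_+V$ and $Y(\partial_-V')>y$.
\end{theorem}

Theorem~\ref{thm:surgery} is modeled on the surgery theorem of Gromov--Lawson~\cite{GL} and Schoen--Yau~\cite{SY}, on its quantitative form due to Ammann--Dahl--Humbert~\cite{ADH}, and on the construction of mean convex handlebodies by Lawson--Michelsohn~\cite{LM}. In CR geometry, the results of this kind known to us concern handles of index one: Cheng--Chiu~\cite{CC} and Cheng--Chiu--Ho~\cite{CCH} showed that connected sums preserve positivity, and Dietrich~\cite{D} studied the supremum of $Y$ under such operations. We allow every index. No codimension assumption appears, because the attaching sphere of a Stein handle is isotropic and so has homogeneous codimension at least $n+2\geq3$. We do not determine the best value of $\Lambda_n$, and we make no claim about necessary conditions for $Y>0$ when $n\geq2$.

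The main difficulty is to find a handle which is strictly pseudoconvex and whose curvature can be computed. The usual handles, due to Eliashberg~\cite{E} (see also~\cite{CE,FK}), are built from solutions of a differential inequality that controls only the Levi form. We use a different one. Along the stable disc of a critical point we write $\phi=q-2\Real w$, where $w$ is holomorphic and $q\geq0$ vanishes exactly on the disc. We then replace the level set $\{q=2\Real w\}$ by
\[ \{q=2\Real F\},\qquad\text{where}\quad F+\delta\log F=w \]
and $\delta>0$ is small. The new defining function differs from $\phi$ by a pluriharmonic function, so strict pseudoconvexity is automatic. A single explicit contact form turns out to have positive curvature along the whole handle. This yields a Hardy inequality with a universal constant, and a partition of unity finishes the argument.

The paper is organized as follows. In Section~\ref{sec:handle} we construct the handle. In Section~\ref{sec:curvature} we estimate its curvature. In Section~\ref{sec:yamabe} we estimate the CR Yamabe constant and prove the results stated above.

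\section{The handle and normal coordinates}
\label{sec:handle}

In this section and the next, $V=\{0\leq\phi\leq b\}$ is a Stein cobordism such that $\phi$ is real-analytic near $V$ and has exactly one critical point $p$, which is nondegenerate of index $k$. Note that $\phi(p)>0$. Norms and covariant derivatives refer to the K\"ahler metric $g=(\phi_{i\bar j})$. The Hermitian product $\langle\cdot,\cdot\rangle$ of $(1,0)$-forms is linear in the first slot, and $\nabla^2$ denotes the $(2,0)$-part of the Hessian.

Let $\Delta$ be the stable manifold of $p$ for the gradient of $\phi$, continued slightly beyond $\partial_-V$. It is a real-analytic submanifold of dimension $k$, and $\Delta_0:=\Delta\cap V$ is a compact disc. The gradient flow expands the form $\Imaginary\partial\phi$ exponentially and contracts vectors tangent to $\Delta$. Hence
\begin{equation}
\label{eqn:isotropic}
 \Imaginary\partial\phi=0\quad\text{on } T\Delta ,
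\end{equation}
and $\Delta$ is isotropic for the K\"ahler form (cf.\ \cite{CE}). Each $x\in\Delta$ is therefore the center of holomorphic coordinates $z=(z',z'')\in\mathbb{C}^k\times\mathbb{C}^{N-k}$ which are unitary at $x$ and in which $T_x\Delta=\mathbb{R}^k\times\{0\}$. We call these \emph{normal coordinates} and write $z'=x'+iy'$. The dot product is complex bilinear.

\begin{lemma}
\label{lem:w}
There is a holomorphic function $w$ near $\Delta_0$, real on $\Delta$, such that $q:=\phi+2\Real w$ satisfies
\begin{equation}
\label{eqn:normal}
 q=2\lvert y'\rvert^2+\lvert z''\rvert^2+O(\lvert z\rvert^3)
\end{equation}
in normal coordinates at every point of $\Delta$ near $\Delta_0$.
\end{lemma}

\begin{proof}
Let $\tilde\phi(z,\bar\zeta)$ be the polarization of $\phi$. Let $u\mapsto\zeta(u)$ be a local real-analytic parametrization of $\Delta$, extended to complex $u$, and put $\zeta^*(u):=\overline{\zeta(\bar u)}$. Consider the holomorphic function
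\[ D(z,u):=\tilde\phi\bigl(z,\zeta^*(u)\bigr)-\tfrac12\tilde\phi\bigl(\zeta(u),\zeta^*(u)\bigr). \]
In normal coordinates at $x$ we have $\phi=2\Real h+\lvert z\rvert^2+O(\lvert z\rvert^3)$, where $h$ is a holomorphic polynomial with $h(0)$ real. We may take $\zeta(u)=(u,0)+O(\lvert u\rvert^2)$. By~\eqref{eqn:isotropic}, $\Imaginary h(\zeta(u))=O(\lvert u\rvert^3)$ for real $u$. Therefore
\[ D(z,u)=h(z)+z'\cdot u-\tfrac12u\cdot u+O(\lvert z\rvert^3+\lvert u\rvert^3). \]
Thus $D(z,\cdot)$ has a unique critical point near $0$. It is nondegenerate, and it equals $0$ when $z=0$. Let $-w(z)$ be the critical value. This does not depend on the coordinates or on the parametrization, so the local definitions agree near $\Delta$. Finally, $-w=h+\frac12z'\cdot z'+O(\lvert z\rvert^3)$, which gives the lemma.
\end{proof}

Let $d$ be the distance to $\Delta$. By~\eqref{eqn:normal}, $q$ is comparable to $d^2$ near $\Delta_0$. At a point $(iy',z'')$ in normal coordinates we have $\partial q=-2iy'\cdot dz'+\bar z''\cdot dz''+O(d^2)$. Hence
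\begin{equation}
\label{eqn:dq}
 \bigl(1-O(d)\bigr)q\leq\lvert\partial q\rvert^2\leq\bigl(2+O(d)\bigr)q,\qquad
 \lVert\nabla^2q\rVert\leq1+O(d),
\end{equation}
where $\lVert\cdot\rVert$ is the operator norm. Along $\Delta$ we have $dw=-\partial\phi$, and the gradient of $\phi$ is tangent to $\Delta$. So at the center of normal coordinates $dw=c\cdot dz'$ with $c\in\mathbb{R}^k$. Since $\Imaginary w=c\cdot y'+O(d^2)$ at $(iy',z'')$, we get
\begin{equation}
\label{eqn:dqdw}
 \langle\partial q,dw\rangle=-2i\Imaginary w+O(d^2).
\end{equation}

\begin{lemma}
\label{lem:regular}
There are a neighborhood $U$ of $\Delta_0$ and a number $\delta_0>0$ such that, at each point of $U\setminus\Delta$,
\[ dq-2\Real(\sigma\,dw)\neq0 \]
for all $\sigma\in\mathbb{C}$ with $\lvert\sigma\rvert\leq1$ and $\Real\sigma\geq q/(q+2\delta_0)$.
\end{lemma}

\begin{proof}
We find real vector fields $S$ with $Sq-2\Real(\sigma Sw)>0$.

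First we work near $p$, where $w|_\Delta=-\phi/2$ has a nondegenerate minimum. Complexify real-analytic Morse coordinates on $\Delta$ together with a real-analytic unitary frame for the orthogonal complement of $T\Delta\oplus JT\Delta$. This gives holomorphic coordinates $(z',z'')$ centered at $p$ in which $\Delta=\{y'=0,\ z''=0\}$ and $w(z',0)=w(p)+z'\cdot z'$. Moreover, $\partial w/\partial z''$ vanishes on $\Delta$, and hence on $\{z''=0\}$. Thus
\begin{align*}
 w&=w(p)+z'\cdot z'+C(z'',z'')+O(\lvert z\rvert d^2),\\
 q&=A(y',y')+\lvert z''\rvert^2+O(\lvert z\rvert d^2),
\end{align*}
with $A$ positive definite and $C$ complex bilinear. The Hessian of $\phi$ at $p$ is positive on the orthogonal complement of $T_p\Delta$. It follows that $2\lvert C(z'',z'')\rvert<\lvert z''\rvert^2$ for $z''\neq0$. Define $S$ by $Sz'=-\bar z'$ and $Sz''=z''$. This field is tangent to $\Delta$ and vanishes at $p$, so it preserves the order of the remainders. We obtain
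\[
 Sq-2\Real(\sigma Sw)\geq2A(y',y')+2\lvert z''\rvert^2-4\lvert C(z'',z'')\rvert+4\lvert z'\rvert^2\Real\sigma-O(\lvert z\rvert d^2),
\]
which is positive near $p$ and off $\Delta$.

Away from $p$, let $S$ be the gradient of $-\Real w$. Then $Sw$ is real, and it is bounded above by a negative constant. Also $S$ is tangent to $\Delta$, so $Sq=O(q)$. Hence $Sq-2\Real(\sigma Sw)\geq cq/(q+2\delta_0)-O(q)$ for some $c>0$. This is positive if $U$ and $\delta_0$ are small.
\end{proof}

Shrink $U$ so that $\overline U\subset\{\phi<b\}$, so that $q>0$ on $U\setminus\Delta$, and so that $q/2+\lvert\Imaginary w\rvert<1$ on $U$. Fix $\chi\in C_c^\infty(U)$ with $0\leq\chi\leq1$ and $\chi=1$ on a neighborhood $U_1$ of $\Delta_0$. For $0<\delta\leq\delta_0$, define a function $W$ on $U\setminus\Delta$, with values in the right half-plane, by
\begin{equation}
\label{eqn:W}
 \Real W=q/2,\qquad\Imaginary W+\delta\arg W=\Imaginary w .
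\end{equation}
The left side of the second equation is an increasing diffeomorphism in $\Imaginary W$, so $W$ is well defined and smooth. It satisfies
\begin{equation}
\label{eqn:Wsize}
 q/2\leq\lvert W\rvert\leq q/2+\lvert\Imaginary w\rvert<1 ,
\end{equation}
and it converges smoothly to $q/2+i\Imaginary w$ on compact subsets of $U\setminus\Delta$ as $\delta\to0$. Set
\[ \psi:=\phi+2\delta\chi\log\lvert W\rvert,\qquad M_\delta:=\{\psi=0\}. \]
Then $\psi\leq\phi$, with equality outside $U$, and $\psi\to-\infty$ along $\Delta_0$.

\begin{proposition}
\label{prop:handle}
For small $\delta$, the set $\{0\leq\psi\leq b\}$ is a trivial Stein cobordism contained in $V$. The function $\psi$ has no critical points there, and its level sets are strictly pseudoconvex.
\end{proposition}

\begin{proof}
The map $\zeta\mapsto\zeta+\delta\log\zeta$ is injective on $\mathbb{C}\setminus(-\infty,0]$. Indeed, it preserves the sign of the imaginary part, it is increasing on the positive axis, and the imaginary part of its derivative has a fixed sign on each of the upper and lower half-planes. Let $\omega_\delta$ be its inverse, which is a rescaled Wright omega function. On $U_1\setminus\Delta$, equation~\eqref{eqn:W} gives $W+\delta\log W=w+\psi/2$. Hence $q=2\Real\omega_\delta(w+\psi/2)$. Differentiating, we get
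\begin{equation}
\label{eqn:dpsi}
 (\Real\sigma)\,d\psi=dq-2\Real(\sigma\,dw),\qquad\sigma:=\frac{W}{W+\delta}.
\end{equation}
Since $\Real W=q/2>0$, we have $\lvert\sigma\rvert\leq1$, $\lvert1-\sigma\rvert\leq1$ and $\Real\sigma\geq q/(q+2\delta)$. By Lemma~\ref{lem:regular}, $d\psi\neq0$ on $U_1\setminus\Delta$. There the level set $\{\psi=c\}$ has the defining function $q-2\Real\omega_\delta(w+c/2)$, whose complex Hessian is $g$. So it is strictly pseudoconvex.

On the compact set $V\setminus U_1$, the function $\psi$ converges smoothly to $\phi$ as $\delta\to0$, and the same conclusions hold. Finally, $e^{C\psi}$ is strictly plurisubharmonic near $\{0\leq\psi\leq b\}$ for large $C$.
\end{proof}

\section{A formula for the curvature of the handle}
\label{sec:curvature}

We begin with a general computation. Let $\rho$ be a strictly plurisubharmonic defining function for a hypersurface $M$, let $g=(\rho_{i\bar j})$, and let $\theta=i\bar\partial\rho|_M$. Put $G:=\lvert\partial\rho\rvert^2$ and $H:=T^{1,0}M$. Let $\nu$ be the unit $(1,0)$-vector with $\partial\rho(\nu)=\sqrt G$. The subscript $H$ indicates that a trace or a norm is taken over $H$.

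\begin{lemma}
\label{lem:formula}
Let $f$ be a real function near $M$, and set
\[ \Upsilon:=f-\frac{1}{2N}\log G,\qquad\beta:=\nabla^2\rho(\nu,\cdot)-2N\sqrt G\,\partial f . \]
Then the scalar curvature of $\hat\theta=e^\Upsilon\theta$ satisfies
\begin{equation}
\label{eqn:formula}
 \frac Gn e^\Upsilon\hat R=N-\Real\beta(\nu)-\frac{1}{4N}\lvert\beta\rvert_H^2-\frac{2N}{n}G\tr_H(f_{i\bar j})+\frac Gn\tr_H\Ric_g .
\end{equation}
\end{lemma}

\begin{proof}
Let $\mathcal{J}(\rho)=\det(\rho_{i\bar j})(G-\rho)$ be Fefferman's Monge--Amp\`ere determinant in local coordinates. We use three known formulas, from~\cite{LL}, \cite{LLS} and~\cite{JL} respectively:
\begin{align*}
 R&=-\tr_H\bigl(\log\mathcal{J}(\rho)\bigr)_{i\bar j}+nN/G,\\
 \Delta_bu&=2\tr_H(u_{i\bar j})-2nG^{-1/2}\Real\partial u(\nu),\\
 e^\Upsilon\hat R&=R-N\Delta_b\Upsilon-nN\lvert\partial_b\Upsilon\rvert^2 .
\end{align*}
Here $u$ is real and $\Delta_bu=u_\alpha{}^\alpha+u_{\bar\alpha}{}^{\bar\alpha}$. The first formula can be rewritten as
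\[ R=\tr_H\Ric_g-\tr_H(\log G)_{i\bar j}+n(n+2)/G . \]
By the choice of the coefficient in $\Upsilon$, the second derivatives of $\log G$ cancel in $R-N\Delta_b\Upsilon$. For the first derivatives we have $\partial G=\partial\rho+\sqrt G\,\nabla^2\rho(\nu,\cdot)$. Thus
\[ \sqrt G\,\partial\log G(\nu)=1+\nabla^2\rho(\nu,\nu),\qquad\partial\Upsilon|_H=-\frac{\beta|_H}{2N\sqrt G}. \]
Substituting these gives~\eqref{eqn:formula}.
\end{proof}

We apply this to $M_\delta\cap U_1$, with
\[ \rho:=q-2\Real F,\qquad F:=\omega_\delta(w). \]
The function $F$ is holomorphic and equals $W$ on $M_\delta\cap U_1$. The metric $(\rho_{i\bar j})$ is the fixed metric $g$. At a point of $M_\delta\cap U_1$ write $W=re^{it}$ with $\lvert t\rvert<\pi/2$, so that $q=2r\cos t$. Introduce the $(1,0)$-forms
\[
 v:=\frac{\partial q}{\sqrt r},\qquad
 \gamma:=\sqrt r\,d\log F=\frac{\sqrt r\,dw}{W+\delta},\qquad
 \alpha:=\frac{\partial\rho}{\sqrt r}=v-e^{it}\gamma .
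\]
Then
\begin{equation}
\label{eqn:gamma}
 G=r\lvert\alpha\rvert^2,\qquad e^{it}\gamma|_H=v|_H,\qquad e^{it}\gamma(\nu)=v(\nu)-\lvert\alpha\rvert .
\end{equation}
Differentiating $dF=\frac{F}{F+\delta}\,dw$ gives
\[ \nabla^2\rho=B-(1-\sigma)e^{it}\gamma\otimes\gamma,\qquad B:=\nabla^2q-\sigma\nabla^2w . \]
The tensor $B$ is bounded independently of $\delta$.

For $s>0$, let $O_\delta(s)$ be the part of $M_\delta\cap U_1$ where $r<s$. By~\eqref{eqn:Wsize} it is relatively compact in $U_1$ when $s$ is small. A \emph{neck sequence} is a sequence of points $x_j\in M_{\delta_j}\cap U_1$ with $\delta_j\to0$ and $r(x_j)\to0$. We omit the index $j$, and we denote limits by the same letters.

\begin{lemma}
\label{lem:limits}
Every neck sequence has a subsequence converging to a point $x_\infty\in\Delta_0$, along which $t$, $\sigma$ and $v$ converge, with
\begin{equation}
\label{eqn:v}
 2\cos t\leq\lvert v\rvert^2\leq4\cos t ,
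\end{equation}
and along which one of the following holds.
\begin{enumerate}
\item[(A)] $\lvert\gamma\rvert\to\infty$, and $x_\infty\neq p$.
\item[(B)] $\gamma$ converges, and in the limit $\sigma=0$, $\lVert B\rVert\leq1$ and $\langle v,\gamma\rangle=-2it$. With $m:=\lvert\gamma\rvert^2$,
\begin{equation}
\label{eqn:alpha}
 \lvert\alpha\rvert^2=\lvert v\rvert^2+m+4t\sin t,\qquad m+2\leq\lvert\alpha\rvert^2\leq m+11 .
\end{equation}
\end{enumerate}
If $x_\infty=p$, then $\sqrt r/\delta\to0$.
\end{lemma}

\begin{proof}
Since $q\leq2r$, the points approach $\Delta_0$, and~\eqref{eqn:v} follows from~\eqref{eqn:dq}. If $x_\infty=p$, then $\delta\log r=\Real(w-W)\to-\phi(p)/2<0$. Hence $\sqrt r/\delta\to0$ and $\gamma\to0$.

Suppose that $\gamma$ is bounded and $x_\infty\neq p$. Then $\lvert dw\rvert$ is bounded below, so $\sqrt r=O(r+\delta)$, and therefore $r=O(\delta^2)$. Thus $r/\delta\to0$ whenever $\gamma$ is bounded. This gives $\sigma\to0$, and then $\lVert B\rVert\leq1$ by~\eqref{eqn:dq}. By~\eqref{eqn:dqdw} and~\eqref{eqn:W},
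\[ \langle v,\gamma\rangle=\frac{\langle\partial q,dw\rangle}{\overline W+\delta}=\frac{-2i\delta t+O(r)}{\overline W+\delta}\longrightarrow-2it . \]
Expanding $\lvert v-e^{it}\gamma\rvert^2$ gives the identity in~\eqref{eqn:alpha}. The bounds follow from~\eqref{eqn:v}, because $2\cos t+4t\sin t\geq2$ and $4+2\pi<11$.
\end{proof}

The next proposition is the main estimate of the paper.

\begin{proposition}
\label{prop:hardy}
There is an $r_0>0$ such that, for all small $\delta$ and all $u\in C_c^\infty(O_\delta(r_0))$,
\begin{equation}
\label{eqn:hardy}
 \cQ(u)\geq\frac{n}{2000}\int\frac{u^2}{r}\,\theta\wedge d\theta^n .
\end{equation}
\end{proposition}

\begin{proof}
Put $\varepsilon:=10^{-3}$ and apply Lemma~\ref{lem:formula} with
\[ f:=-\frac1N\bigl(\log\lvert F+\delta\rvert+\varepsilon\cos\arg F\bigr). \]
We compute
\[ -2N\sqrt G\,\partial f=(\sigma+i\varepsilon\sin t)\lvert\alpha\rvert\gamma,\qquad
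 G\tr_H(f_{i\bar j})=\frac{\varepsilon\cos t}{4N}\lvert\alpha\rvert^2\lvert\gamma\rvert_H^2 . \]
Hence $\beta=B(\nu,\cdot)+\Theta\gamma$, where, by~\eqref{eqn:gamma},
\begin{equation}
\label{eqn:Theta}
\begin{split}
 \Theta&=(\sigma+i\varepsilon\sin t)\lvert\alpha\rvert-(1-\sigma)e^{it}\gamma(\nu)\\
 &=(1+i\varepsilon\sin t)\lvert\alpha\rvert-(1-\sigma)v(\nu).
\end{split}
\end{equation}
Equation~\eqref{eqn:formula} becomes $re^\Upsilon\hat R=n\cE/\lvert\alpha\rvert^2+O(r)$, with
\[
 \cE:=N-\Real B(\nu,\nu)-\Real\bigl(\Theta\gamma(\nu)\bigr)-\frac{1}{4N}\lvert\beta\rvert_H^2-\frac{\varepsilon\cos t}{2n}\lvert\alpha\rvert^2\lvert\gamma\rvert_H^2 .
\]
We claim that $\liminf\cE/\lvert\alpha\rvert^2\geq\varepsilon$ along every neck sequence. It suffices to treat the two cases of Lemma~\ref{lem:limits}.

\emph{Case} (A). Here $\lvert\alpha\rvert\to\infty$. By~\eqref{eqn:gamma} and~\eqref{eqn:Theta},
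\[ \Theta/\lvert\alpha\rvert\to1+i\varepsilon\sin t,\qquad\gamma(\nu)/\lvert\alpha\rvert\to-e^{-it},\qquad\lvert\gamma\rvert_H\leq\lvert v\rvert . \]
Using~\eqref{eqn:v} and $N\geq2$, we find that
\[
 \liminf\frac{\cE}{\lvert\alpha\rvert^2}\geq\cos t+\varepsilon\sin^2t-\frac{1+\varepsilon^2}{2}\cos t-2\varepsilon\cos^2t\geq\varepsilon .
\]

\emph{Case} (B). We compute with the limiting quantities. Put $\tau:=m\sqrt{\cos t}/\lvert\alpha\rvert$. By~\eqref{eqn:alpha},
\begin{equation}
\label{eqn:mcos}
 m\cos t\leq\tau^2+11 .
\end{equation}
We have $\lvert\alpha\rvert\gamma(\nu)=\langle\gamma,\alpha\rangle=2it-me^{-it}$. So the first line of~\eqref{eqn:Theta}, with $\sigma=0$, gives
\[
 -\Real\bigl(\Theta\gamma(\nu)\bigr)=\frac{(m^2-4t^2)\cos t}{\lvert\alpha\rvert^2}+\varepsilon(2t+m\sin t)\sin t .
\]
Since $\lvert v\rvert^2+m\geq2\lvert\langle v,\gamma\rangle\rvert=4\lvert t\rvert$, we have $\lvert\alpha\rvert^2\geq4\lvert t\rvert(1+\lvert\sin t\rvert)$. Also $\lvert t\rvert\cos t\leq\lvert\sin t\rvert$. Therefore $4t^2\cos t\leq\frac12\lvert\alpha\rvert^2$, and
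\begin{equation}
\label{eqn:first}
 -\Real\bigl(\Theta\gamma(\nu)\bigr)\geq\tau^2-\tfrac12+\varepsilon m\sin^2t .
\end{equation}
Next,
\[ \lvert\alpha\rvert^2\lvert\gamma\rvert_H^2=\lvert\gamma\wedge\alpha\rvert^2=\lvert\gamma\wedge v\rvert^2\leq4m\cos t . \]
Together with $\lvert\gamma(\nu)\rvert\leq\sqrt m$ and~\eqref{eqn:mcos}, this yields
\begin{equation}
\label{eqn:second}
 \lvert\beta\rvert_H\leq1+2\tau+2\varepsilon\sqrt{\tau^2+11}\leq(1+8\varepsilon)(1+2\tau).
\end{equation}
It also shows that the last term of $\cE$ is at least $-22\varepsilon(1+\tau^2)$. Combining this with~\eqref{eqn:first}, \eqref{eqn:second}, $\lVert B\rVert\leq1$ and $N\geq2$, we obtain
\begin{align*}
 \cE&\geq\tfrac12+\tau^2-\tfrac18(1+2\tau)^2-33\varepsilon(1+\tau^2)+\varepsilon m\sin^2t\\
 &\geq\bigl(\tfrac18-33\varepsilon\bigr)(1+\tau^2)+\varepsilon m\sin^2t\\
 &\geq\varepsilon\bigl(22+\tau^2+m\sin^2t\bigr).
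\end{align*}
By~\eqref{eqn:mcos} and~\eqref{eqn:alpha}, the last expression is at least $\varepsilon(m+11)\geq\varepsilon\lvert\alpha\rvert^2$. This proves the claim.

It follows that $e^\Upsilon\hat R\geq n\varepsilon/(2r)$ on $O_\delta(r_0)$ when $r_0$ and $\delta$ are small. By conformal covariance,
\[ \cQ_\theta(u)=\cQ_{\hat\theta}\bigl(e^{-n\Upsilon/2}u\bigr)\geq\int e^\Upsilon\hat R\,u^2\,\theta\wedge d\theta^n , \]
and~\eqref{eqn:hardy} follows.
\end{proof}

We now upgrade~\eqref{eqn:hardy} to a Sobolev inequality. The following proposition defines $\Lambda_n$.

\begin{proposition}
\label{prop:sobolev}
There is a constant $\Lambda_n>0$, depending only on $n$, such that, after decreasing $r_0$,
\[ \cQ(u)\geq2\Lambda_n\lVert u\rVert_{2^*}^2 \]
for all small $\delta$ and all $u\in C_c^\infty(O_\delta(r_0))$.
\end{proposition}

\begin{proof}
We show that $\tilde\theta:=\theta/\lvert W\rvert$ has bounded geometry, with universal bounds. Consider a neck sequence as in Lemma~\ref{lem:limits}; the quantities $r,t,\sigma,v,\gamma,\alpha$ are evaluated at $x_j$. Choose smoothly convergent holomorphic charts $z$ which are centered and unitary at $x_j$. If $x_\infty\neq p$, take $z_N$ to be a multiple of $w-w(x_j)$. Put $\lambda:=\max\{1,\lvert\gamma\rvert\}$ and rescale by
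\[ z=\sqrt r\,Z^\lambda,\qquad Z^\lambda:=(Z_1,\dots,Z_n,\lambda^{-1}Z_N). \]
The function $\Xi:=F/F(x_j)$ solves
\[ \sigma(\Xi-1)+(1-\sigma)\log\Xi=\frac{w-w(x_j)}{W(x_j)+\delta}. \]
If $x_\infty\neq p$, the right side equals $\kappa Z_N$ with $\lvert\kappa\rvert=\lvert\gamma\rvert/\lambda\leq1$. If $x_\infty=p$, it tends to zero, and we put $\kappa=0$. The left side is $\Xi-1+O(\lvert\Xi-1\rvert^2)$, uniformly in $\sigma$. So, along a subsequence and on a ball in $\mathbb{C}^N$ of universal radius, $\Xi$ converges to a holomorphic function determined by the limits of $\sigma$ and $\kappa$. On this ball $\rho/r$ converges smoothly to
\[
 \rho_\infty=2\cos t+2\Real v(Z^\lambda)+\lvert Z^\lambda\rvert^2+\Real B_\infty(Z^\lambda,Z^\lambda)-2\Real(e^{it}\Xi),
\]
where $B_\infty=\nabla^2q(x_\infty)$, and $\tilde\theta$ converges to $\lvert\Xi\rvert^{-1}i\bar\partial\rho_\infty$.

The parameters $t$, $v$, $B_\infty$, $\lambda^{-1}$, $\sigma$, $\kappa$ of the limit lie in a compact set depending only on $n$. The function $\rho_\infty$ is plurisubharmonic. By Lemma~\ref{lem:limits}, its Monge--Amp\`ere determinant at the origin is
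\[ \mathcal{J}(\rho_\infty)(0)=\lim\lvert\alpha\rvert^2/\lambda^2\geq1 . \]
Thus all limits belong to one compact family of strictly pseudoconvex pseudohermitian manifolds, which depends only on $n$.

By Darboux's theorem with parameters, nearby members of such a family are uniformly comparable to a ball in the Heisenberg group. Hence there are constants $s$ and $C$, depending only on $n$, such that the following statements hold for $\tilde\theta$ at every $x\in O_\delta(r_0)$, once $r_0$ and $\delta$ are small:
\begin{itemize}
\item the scalar curvature at $x$ is at most $C$ in absolute value;
\item the Carnot--Carath\'eodory balls $B(x,s/2)$ and $B(x,5s)$ have volumes between $C^{-1}$ and $C$;
\item the Folland--Stein inequality~\cite{FS}
\begin{equation}
\label{eqn:FS}
 \lVert u\rVert_{2^*}^2\leq C\int\bigl(\lvert\partial_bu\rvert^2+u^2\bigr)
\end{equation}
holds for $u$ supported in $B(x,2s)$.
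\end{itemize}
Take a maximal $s$-separated set $\{x_i\}$ in $O_\delta(r_0)$. The balls $B(x_i,2s)$ have overlap at most $C^2$. Choose Lipschitz cutoffs $\eta_i$ with horizontal gradient $O(1/s)$, supported in $B(x_i,2s)$ and equal to one on $B(x_i,s)$. For $u\in C_c^\infty(O_\delta(r_0))$ we have $\lVert u\rVert_{2^*}^2\leq\sum\lVert\eta_iu\rVert_{2^*}^2$. So~\eqref{eqn:FS} holds for all such $u$, with a larger universal constant.

Finally, in terms of $\tilde\theta$, inequality~\eqref{eqn:hardy} reads $\cQ(u)\geq\frac{n}{2000}\int u^2$. Since the scalar curvature is bounded, the right side of~\eqref{eqn:FS} is at most a universal multiple of $\cQ(u)$.
\end{proof}

\section{The CR Yamabe constant after surgery}
\label{sec:yamabe}

We use the following standard stability property.

\begin{lemma}
\label{lem:stable}
Let $(M_j,\theta_j)$ be closed strictly pseudoconvex hypersurfaces with contact forms, converging smoothly to $(M,\theta)$, and suppose that $Y(M)>0$. Then $\liminf Y(M_j)\geq Y(M)$. Moreover, for large $j$ we have $\cQ_{\theta_j}(u)\geq c\int(\lvert\partial_bu\rvert^2+u^2)$, where $c>0$ depends only on $(M,\theta)$.
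\end{lemma}

\begin{proof}
By Gray's theorem we may identify the contact structures by diffeomorphisms converging smoothly to the identity. Then
\[ \lvert\cQ_{\theta_j}(u)-\cQ_\theta(u)\rvert\leq o(1)\int\bigl(\lvert\partial_bu\rvert^2+u^2\bigr). \]
Since $Y(M)>0$, the integral is bounded by a multiple of $\cQ_\theta(u)$. Both statements follow.
\end{proof}

\begin{proposition}
\label{prop:one}
Let $V$ be as in Section~\ref{sec:handle}. If $0<y\leq\Lambda_n$ and $Y(\partial_-V)>y$, then $Y(M_\delta)>y$ for all small $\delta$.
\end{proposition}

\begin{proof}
Fix $y'$ with $y<y'<\min\{Y(\partial_-V),2\Lambda_n\}$, and fix $r_0$ as in Section~\ref{sec:curvature}. Give $M_\delta$ the contact form $(1-\chi+\chi\Real\sigma)\,i\bar\partial\psi$. By~\eqref{eqn:dpsi}, it equals $i\bar\partial\rho$ on $U_1$. By~\eqref{eqn:dq} and~\eqref{eqn:gamma},
\begin{equation}
\label{eqn:dlog}
 \lvert\partial_b\log r\rvert^2\leq C/r\quad\text{on } O_\delta(r_0).
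\end{equation}
In this proof, $C$ denotes constants independent of $\delta$ and of the number $r_1\in(0,r_0/4)$ chosen below.

First consider a function $u$ on $M_\delta$ which vanishes on $O_\delta(r_1)$. By~\eqref{eqn:Wsize}, its support stays a distance from $\Delta_0$ that is bounded below independently of $\delta$. In the definitions of $\psi$ and of the contact form, multiply $\chi$ by a cutoff which vanishes near $\Delta_0$ and equals one outside a sufficiently small neighborhood of $\Delta_0$. This produces closed hypersurfaces with contact forms which agree with $M_\delta$ near the support of $u$. As $\delta\to0$, they converge smoothly to $(\partial_-V,i\bar\partial\phi)$. By Lemma~\ref{lem:stable}, if $\delta$ is small in terms of $r_1$, then $\lvert R\rvert\leq C$ on the support of $u$, and
\begin{equation}
\label{eqn:outer}
 \cQ(u)\geq y'\lVert u\rVert_{2^*}^2,\qquad\int\bigl(\lvert\partial_bu\rvert^2+u^2\bigr)\leq C\cQ(u).
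\end{equation}
Let $\eta_0$ be a fixed function of $r$ which equals one on $O_\delta(r_0/2)$ and is supported in $O_\delta(r_0)$. Applying~\eqref{eqn:hardy} to $\eta_0u$, and using~\eqref{eqn:dlog} and~\eqref{eqn:outer}, we get
\begin{equation}
\label{eqn:outerhardy}
 \int_{O_\delta(r_0/2)}\frac{u^2}{r}\leq C\cQ(\eta_0u)\leq C\cQ(u).
\end{equation}

Now let $u$ be arbitrary. Choose a smooth function $\varphi$ of $\log r$ which vanishes on $O_\delta(r_1)$, equals $\pi/2$ outside $O_\delta(r_0/2)$, and has derivative at most $C/\log(r_0/r_1)$ in absolute value. Put $u_1:=u\cos\varphi$ and $u_2:=u\sin\varphi$. By~\eqref{eqn:dlog},
\begin{align*}
 \cQ(u)&=\cQ(u_1)+\cQ(u_2)-\frac{4N}{n}\int\lvert\partial_b\varphi\rvert^2u^2\\
 &\geq\cQ(u_1)+\cQ(u_2)-\frac{C}{\log^2(r_0/r_1)}\int_{O_\delta(r_0/2)}\frac{u_1^2+u_2^2}{r}.
\end{align*}
Apply Propositions~\ref{prop:hardy} and~\ref{prop:sobolev} to $u_1$, and apply~\eqref{eqn:outer} and~\eqref{eqn:outerhardy} to $u_2$. Since $\lVert u\rVert_{2^*}^2\leq\lVert u_1\rVert_{2^*}^2+\lVert u_2\rVert_{2^*}^2$, we conclude that, for small $r_1$,
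\[ \cQ(u)\geq\Bigl(1-\frac{C}{\log^2(r_0/r_1)}\Bigr)y'\,\lVert u\rVert_{2^*}^2 . \]
Choose first $r_1$ and then $\delta$ sufficiently small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
After a small perturbation in the interior of $V$, we may assume that $\phi$ is a Morse function with distinct critical values. We argue by induction on the number of critical points. If there are none, take $V'=V$.

Otherwise, choose $a'$ slightly larger than $a$, and choose a regular value $b'<b$ such that exactly one critical value lies below $b'$. Smooth functions can be approximated by real-analytic ones~\cite{Gr}. So, by a further $C^\infty$-small perturbation in the interior, we may assume that $\phi$ is real-analytic near $\{a'\leq\phi\leq b'\}$. By Lemma~\ref{lem:stable}, we still have $Y(\{\phi=a'\})>y$. Subtract a constant so that $a'=0$, and apply Propositions~\ref{prop:handle} and~\ref{prop:one} to $\{0\leq\phi\leq b'\}$.

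The resulting function $\psi$ equals $\phi$ near $\{\phi=b'\}$, and we extend it by $\phi$ above this level. For large $C$, the function $e^{C\psi}$ makes $\{0\leq\psi\leq b\}\subset V$ a Stein cobordism. It is a Morse function with distinct critical values and with one critical point fewer than $\phi$. The upper boundary is $\partial_+V$, and the lower boundary has CR Yamabe constant greater than $y$. This completes the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A Stein domain has a defining function which is strictly plurisubharmonic near its closure. Thus $V=\overline\Omega$ is a Stein cobordism with $\partial_-V=\emptyset$. Apply Theorem~\ref{thm:surgery} with $y=\Lambda_n$. The level sets which foliate $V'$ bound the required domains $\Omega_s$. By Gray's theorem, their boundaries are all contactomorphic.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
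If the contact structure is Stein fillable, Theorem~\ref{thm:main} gives a compatible embeddable CR structure with $Y>0$. Its Paneitz operator is nonnegative by~\cite{T}.

The converse combines known results. A closed CR three-manifold with $Y>0$ and nonnegative Paneitz operator is embeddable~\cite{CCY12}. By~\cite{HL} and resolution of singularities, it is the strictly pseudoconvex boundary of a compact complex surface. By Bogomolov--de Oliveira~\cite{BdO}, the contact structure of such a boundary is Stein fillable.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:groups}]
Embed a presentation complex of the group in $\mathbb{C}^N$, where $N\geq3$, and let $K$ be a smooth regular neighborhood. It is an almost complex handlebody with handles of index at most two. Hence $\pi_1(\partial K)\cong\pi_1(K)$, and by Eliashberg's theorem~\cite{E}, $K$ is diffeomorphic to the closure of a Stein domain. Now apply Theorem~\ref{thm:main}.
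\end{proof}

\end{document}
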